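\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\C}{\mathcal C}
\newcommand{\PCf}{\mathbb P\mathcal C_{\mathrm{fill}}}
\newcommand{\Teich}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\Once}{\mathcal O}
\newcommand{\ds}{d_{\mathrm{sym}}}
\newcommand{\Mod}{\operatorname{Mod}^{\pm}}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Mar}{Mar}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

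\title{Isometries and quasi-isometries of filling geodesic currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Royden theorem for projective filling geodesic currents on closed surfaces. For the extended Thurston metric and for its symmetrization, every isometry between connected open subsets is induced by a homeomorphism of the surfaces. In particular, the isometry group is the extended mapping class group. The proof also determines the automorphisms of the intersection form. We then show that the genus is a quasi-isometry invariant of these spaces, and that every quasi-isometry is close to a mapping class on the thick part. For the symmetrized metric, closeness can fail on the whole space, and the space is not quasi-isometric to Teichm\"uller space.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ and $S'$ are closed, connected, orientable surfaces of genus at least two, and $\Mod(S)$ is the extended mapping class group. Bonahon's cone $\C(S)$ of geodesic currents carries an intersection form $i$. The projective classes of filling currents form an infinite-dimensional space $\PCf(S)$, which contains the Teichm\"uller space $\Teich(S)$. For a filling current $\mu$ and any current $\nu$, put
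\[
\Dil(\mu,\nu)=\max_{\xi\in\C(S)\setminus\{0\}}\frac{i(\nu,\xi)}{i(\mu,\xi)} .
\]
The \emph{extended Thurston metric} on $\PCf(S)$ and its \emph{symmetrization} are
\[
d(\mu,\nu)=\log\Big(\Dil(\mu,\nu)\,\frac{\ent(\nu)}{\ent(\mu)}\Big),
\qquad
\ds(\mu,\nu)=d(\mu,\nu)+d(\nu,\mu)=\log\big(\Dil(\mu,\nu)\Dil(\nu,\mu)\big),
\]
where $\ent(\mu)$ is the exponential growth rate of closed curves ordered by intersection with $\mu$.

The metric $\ds$ is due to Sapir \cite{Sap}. Jyothis and Mart\'inez-Granado computed the horofunction boundary of $d$, and deduced that surfaces of different genera give spaces that are not isometric for $d$ \cite[Theorem~1.2]{JMG}. They asked whether the same holds for $\ds$, and whether it holds up to quasi-isometry \cite[Section~10]{JMG}. We answer both questions, and we determine all isometries, including the locally defined ones.

\subsection{Isometric rigidity}
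A homeomorphism $\varphi\colon S\to S'$ induces a map $\varphi_*$ on currents that preserves both metrics.

\begin{theorem}\label{thm:royden}
Let $U\subset\PCf(S)$ and $U'\subset\PCf(S')$ be non-empty open sets, with $U$ connected. Let $f\colon U\to U'$ be a bijection that preserves $d$, or that preserves $\ds$. Then $f=\varphi_*|_U$ for a homeomorphism $\varphi\colon S\to S'$, which is unique up to isotopy. In particular,
\[
\operatorname{Isom}(\PCf(S),d)=\operatorname{Isom}(\PCf(S),\ds)=\Mod(S).
\]
\end{theorem}

The model is Royden's theorem on the Teichm\"uller metric \cite{Roy}. For the Thurston metric on $\Teich(S)$, the isometry group was found by Walsh \cite{Wal}, and local rigidity was proved by Pan \cite{Pan} and by Huang, Ohshika and Papadopoulos \cite{HOP}. In contrast with those results, Theorem~\ref{thm:royden} has no exception in genus two, because the hyperelliptic involution acts non-trivially on currents.

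\subsection{Automorphisms of the intersection form}
A point of $\Teich(S)$ is determined by the lengths of simple curves, but a current is not. So Ivanov's theorem on the curve complex is not enough to identify an isometry. The missing step is the following statement.

\begin{theorem}\label{thm:pairs}
Let $F,G\colon\C(S)\to\C(S')$ be bijections such that $i(F\mu,G\nu)=i(\mu,\nu)$ for all $\mu,\nu$. Then $F=\lambda\varphi_*$ and $G=\lambda^{-1}\varphi_*$ for some $\lambda>0$ and some homeomorphism $\varphi\colon S\to S'$.
\end{theorem}

\begin{corollary}\label{cor:ivanov}
The group of bijections of $\C(S)$ preserving $i$ is $\Mod(S)$. The same holds for bijections of the set of primitive closed geodesics of $S$.
\end{corollary}

Jyothis \cite{Jyo} showed that the group of homeomorphisms of $\C(S)$ preserving $i$ surjects onto $\Mod(S)$ in genus at least three, and left injectivity open as a case of Ivanov's meta-conjecture. Corollary~\ref{cor:ivanov} settles it.

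\subsection{Quasi-isometric rigidity}
We require a quasi-isometry for $d$ to have $\ds$-coarsely dense image, so that it is also a quasi-isometry for $\ds$. Let $O\subset\PCf(S)$ be the $\Mod(S)$-orbit of a point of $\Teich(S)$. Every thick part of $\Teich(S)$ lies within bounded distance of $O$.

\begin{theorem}\label{thm:qi}
Let $f\colon\PCf(S)\to\PCf(S')$ be a quasi-isometry for $d$ or for $\ds$. Then $S$ and $S'$ have the same genus. Moreover, there is a homeomorphism $\varphi\colon S\to S'$ such that $\ds(f(x),\varphi_*x)$ is bounded for $x\in O$.
\end{theorem}

The same method proves a conjecture of Sapir \cite[Section~1.2]{Sap}.

\begin{corollary}\label{cor:sapir}
The spaces $(\PCf(S),\ds)$ and $(\Teich(S),\ds)$ are not quasi-isometric.
\end{corollary}

For the Teichm\"uller metric, every quasi-isometry of $\Teich(S)$ is at bounded distance from an isometry, by Eskin, Masur and Rafi \cite{EMR}. The analogue for currents is false, so the restriction to $O$ in Theorem~\ref{thm:qi} cannot be dropped.

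\begin{theorem}\label{thm:flex}
There are uncountably many quasi-isometries of $(\PCf(S),\ds)$ that are the identity on $O$ and are pairwise at infinite distance.
\end{theorem}

\subsection{Notational convention}
We often write a current in place of its projective class. Closed geodesics are primitive and unoriented, and are regarded as currents. A non-trivial element of $\pi_1(S)$ also denotes the corresponding multiple of a closed geodesic. A \emph{multicurve} is a finite positive combination of closed geodesics, which may cross. We write $\nu\preceq\mu$ if $i(\nu,\cdot)\le i(\mu,\cdot)$.

\subsection{Outline of the paper and key ideas}
\begin{enumerate}
\item[\S2] We recall what we need about currents and their pseudo-metrics.
\item[\S3] We show that closed geodesics are exactly the currents that can realize $\Dil$ on an open set of pairs. This adapts the \emph{locking} of periodic orbits in ergodic optimization, found by Yuan and Hunt \cite{YH}.
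\item[\S4] We use locking to prove that local isometries are linear. The horofunction boundary is not used.
\item[\S5] We prove Theorems~\ref{thm:pairs} and~\ref{thm:royden}. Twisting about a simple curve puts an invariant order on the curves that cross it once, which forces them to be fixed. An induction based on Otal's recovery of a current from lengths \cite{Ota} treats the other curves.
\item[\S6] We show that balls of a fixed radius contain many separated points exactly when they are far from $O$. Quasi-isometries therefore coarsely preserve $O$, and the rigidity of mapping class groups applies.
\item[\S7] We build quasi-isometries by changing how often geodesics wind in a collar.
\item[\S8] We list some remaining questions.
\end{enumerate}

\section{Background}

\subsection{Geodesic currents}
Fix a hyperbolic metric $S=\HH/\Gamma$, with length function $\ell$. A current is a $\Gamma$-invariant Radon measure on the space of unoriented geodesics of $\HH$. We use the following facts.
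\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The form $i$ is symmetric, bilinear and continuous. The projectivization of $\C(S)$ is compact, and multiples of closed geodesics are dense \cite{Bon86,Bon88}.
\item\label{C2} Intersection numbers with closed geodesics determine a current \cite[Th\'eor\`eme~2]{Ota} and determine the topology of $\C(S)$ \cite{DLR}. A negatively curved Riemannian metric has a non-atomic Liouville current, whose intersection numbers with closed curves are their lengths \cite{Ota}.
\item\label{C3} A current is filling if and only if every geodesic crosses its support, and if and only if it has positive intersection with every non-zero current \cite{BIPP}. The metric $\ds$ is proper and induces the usual topology on $\PCf(S)$ \cite{Sap}.
\end{enumerate}
The cone over a $\ds$-ball is convex, since $\Dil(\mu,\cdot)$ is subadditive and $1/\Dil(\cdot,\mu)$ is superadditive.

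\begin{lemma}\label{lem:poly}
If a polynomial identity among finitely many of the linear forms $i(\cdot,a)$, $a\in\C(S)$, holds on a non-empty open subset of $\C(S)$, then it holds on the vector space spanned by $\C(S)$. Non-proportional currents give non-proportional linear forms.
\end{lemma}

\begin{proof}
If $\xi$ is in the open set and $\mu_1,\dots,\mu_k$ are currents, then $\xi+\sum t_j\mu_j$ is in the open set for all small $t_j\geq0$. This gives the first claim. The second follows from \ref{C2}.
\end{proof}

\subsection{The pseudo-metric of a current}
For a geodesic $\lambda$, let $\chi_\lambda$ equal $0$ on one side of $\lambda$, $1$ on the other side and $1/2$ on $\lambda$. Following \cite[Section~4]{BIPP}, put
\[
\rho_\mu(x,y)=\int|\chi_\lambda(x)-\chi_\lambda(y)|\,d\mu(\lambda).
\]
This $\Gamma$-invariant pseudo-metric is additive along geodesics. We have $i(\mu,g)\le\rho_\mu(x,gx)$, with equality on the axis of $g$. By \ref{C3} and compactness, for each compact set $\K$ of filling currents there are $\kappa,C>0$ with
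\begin{equation}\label{eq:qi}
\kappa\dist(x,y)-C\le\rho_\mu(x,y)\le C(\dist(x,y)+1)\qquad(\mu\in\K).
\end{equation}

The atoms of a current lie on closed geodesics. The currents with no atom on a given closed geodesic form a dense $G_\delta$, so non-atomic currents are dense. A non-atomic current $\mu_0$ gives measure zero to the geodesics through a point $x$. Indeed, by recurrence almost all of these pass through a second point of $\Gamma x$, and only countably many geodesics do so. Hence $\rho_{\mu_0}$ is continuous, and as $\mu\to\mu_0$ we have $\rho_\mu\to\rho_{\mu_0}$ uniformly on pairs of points at bounded distance.

Let $g\in\Gamma$ have axis $A$, and let $x\notin A$. For a geodesic $\lambda$ disjoint from $A$, let $N_\lambda(x)$ be the number of points $g^jx$ that $\lambda$ separates from $A$. These points are consecutive, since they lie on an equidistant curve. If the geodesics through $x$ have measure zero, counting separated pairs gives
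\begin{equation}\label{eq:disp}
\rho_\mu(x,g^nx)=n\,i(\mu,g)+2\int\min\{n,N_\lambda(x)\}\,d\mu(\lambda),
\end{equation}
where the integral is over the $\langle g\rangle$-orbits of geodesics disjoint from $A$.

\section{Locking of closed geodesics}

\begin{definition}
A pair $(\mu,\nu)$ of filling currents is \emph{locked} at a non-zero current $c$ if $\Dil(\mu',\nu')=i(\nu',c)/i(\mu',c)$ for all $(\mu',\nu')$ in a neighborhood of $(\mu,\nu)$.
\end{definition}

\subsection{Returns to a small disc}
Fix a closed geodesic $c$. For all but countably many $z\in c$, the point $z$ is not a self-crossing of $c$, and every geodesic containing three lifts of $z$ is a lift of $c$. To see this, fix distinct elements $1,\gamma_1,\gamma_2\in\Gamma$ and move $\tilde z$ along a lift of $c$. Collinearity of $\tilde z,\gamma_1\tilde z,\gamma_2\tilde z$ is an analytic condition. If it holds identically, then two of the three limiting ideal points coincide, so two of the three points lie on the same lift of $c$.

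Fix such a point $z$ and a number $R\ge2\ell(c)+2$. Choose an embedded closed disc $D$ centered at $z$, of radius less than $1/2$, that meets $c$ in one diameter. We take $D$ so small that, whenever a segment of length at most $R$ meets three lifts of $D$, their centers lie on one lift of $c$.

For a closed geodesic $a$, let $N(a)$ be the number of times $a$ passes through $D$. Suppose that $a\ne c$ and $N(a)>0$. Cut $a$ at the point nearest to $z$ in each pass, and call the pieces \emph{steps}. A step is \emph{good} if its lift joins two discs whose centers are consecutive lifts of $z$ on a lift of $c$, and is \emph{bad} otherwise. Let $m(a)$ be the number of bad steps and $B(a)$ their total length. Since $a\neq c$, we have $m(a)\ge1$, and there are at most $m(a)$ maximal runs of good steps. We put $B(c)=0$, and $B(a)=\ell(a)$ if $N(a)=0$.

A segment joining two discs centered on a lift of $c$ meets all the discs between them. Hence a bad step and its predecessor have total length greater than $R$. Good steps have length at most $\ell(c)+1\le R/2$. Summing over bad steps gives $m(a)R\le2B(a)+m(a)R/2$, that is,
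\begin{equation}\label{eq:m}
m(a)\le4B(a)/R.
\end{equation}

\begin{lemma}\label{lem:peak}
Let $\K$ be a compact set of filling currents. If $R$ is large enough, there is $\kappa'>0$ such that
\[
i(\mu,a)-N(a)\,i(\mu,c)\ge\kappa'B(a)
\]
for all $\mu\in\K$ and all closed geodesics $a$.
\end{lemma}

\begin{proof}
This is clear if $a=c$ or $N(a)=0$. Otherwise we use \eqref{eq:qi}. A run of $n$ good steps has $\rho_\mu$-length at least $n\,i(\mu,c)-4C$, and the bad steps have total $\rho_\mu$-length at least $\kappa B(a)-Cm(a)$. So the left side is at least $\kappa B(a)-(5C+i(\mu,c))\,m(a)$. Now apply \eqref{eq:m}.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $\mu_0$ be a non-atomic current and let $\delta>0$. There is a neighborhood $V$ of $\mu_0$ with the following property. If $\mu,\mu'\in V$ and $i(\mu,c)=i(\mu',c)$, then $|i(\mu,a)-i(\mu',a)|\le\delta B(a)$ for all closed geodesics $a$.
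\end{lemma}

\begin{proof}
Let $\varepsilon>0$, and choose $r\in(0,1)$ so that $\rho_{\mu_0}\le\varepsilon$ on pairs at distance at most $r$. Choose $T\ge\ell(c)+1$ so that a segment with endpoints within distance $1$ of a geodesic stays within distance $r$ of it, apart from its two end pieces of length $T$. Choose $V$ so that $|\rho_\mu-\rho_{\mu_0}|\le\varepsilon/2$ on pairs at distance at most $T$, for all $\mu\in V$.

The function $\Delta=\rho_\mu-\rho_{\mu'}$ is additive along geodesics, and $|\Delta|\le\varepsilon$ on segments of length at most $T$. It vanishes on each period of a lift of $c$, so $|\Delta|\le\varepsilon$ on every subsegment of such a lift. Consider a run of good steps. Remove its two end pieces, and project the endpoints of what remains to the lift of $c$. The triangle inequalities for $\rho_\mu$ and $\rho_{\mu'}$ give $|\Delta|\le11\varepsilon$ on the run. The bad steps contribute at most $\varepsilon(B(a)+m(a))$ in total. If $N(a)=0$, the whole of $a$ contributes at most $\varepsilon(\ell(a)+1)$. The lemma follows from \eqref{eq:m} when $\varepsilon$ is small.
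\end{proof}

\subsection{Locked currents}

\begin{proposition}\label{prop:lock}
Let $b\ne c$ be closed geodesics and let $\K$ be a compact set of filling currents. There are non-atomic currents $L_b,L_c$ with the following property. If $\mu,\nu\in\K$ are non-atomic and $\nu-\mu=t(L_c-L_b)$ with $t>0$, then $(\mu,\nu)$ is locked at $c$ and $(\nu,\mu)$ is locked at $b$.
\end{proposition}

\begin{proof}
Choose $D$ as in Lemma~\ref{lem:peak} and disjoint from $b$. Let $u\ge0$ be a non-zero smooth function supported in $D$ that is a non-increasing function of the distance to $z$. Take $u$ small enough that multiplying the hyperbolic length element by $1+u$ gives a negatively curved metric, and let $L_c$ be its Liouville current. By reflection symmetry in $D$, the curve $c$ is still a geodesic. Let $\theta$ be the integral of $u$ over a diameter of $D$. The integral over any chord is at most $\theta$. Hence
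\[
\ell(a)\le i(L_c,a)\le\ell(a)+\theta N(a),\qquad i(L_c,c)=\ell(c)+\theta,\qquad i(L_c,b)=\ell(b).
\]
Define $L_b$ in the same way, with $b$ and $c$ exchanged. Then $i(L_c,a)-i(L_b,a)\le\theta N(a)$, with equality for $a=c$.

Put $\lambda=i(\nu,c)/i(\mu,c)=1+t\theta/i(\mu,c)$. By Lemma~\ref{lem:peak} there is $\delta>0$ such that
\[
\lambda\,i(\mu,a)-i(\nu,a)\ge\frac{t\theta}{i(\mu,c)}\big(i(\mu,a)-N(a)\,i(\mu,c)\big)\ge\delta B(a)
\]
for all closed geodesics $a$. Let $(\mu',\nu')$ be close to $(\mu,\nu)$ and put $\lambda'=i(\nu',c)/i(\mu',c)$. The currents $\lambda'\mu'+\nu$ and $\lambda\mu+\nu'$ have the same intersection with $c$, and both are close to the non-atomic current $\lambda\mu+\nu$. Lemma~\ref{lem:stable} now gives $\lambda'\,i(\mu',a)-i(\nu',a)\ge0$ for all $a$. So $\Dil(\mu',\nu')=\lambda'$. The claim for $b$ is symmetric.
\end{proof}

In particular, every closed geodesic $c$ has a pair locked at it. Take $(\eta+tL_b,\eta+tL_c)$, where $\eta$ is non-atomic and interior to $\K$, and $t$ is small. The converse also holds.

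\begin{lemma}\label{lem:converse}
If some pair is locked at a current $m$, then $m$ is a multiple of a closed geodesic.
\end{lemma}

\begin{proof}
Locking is an open condition, so we may assume that the pair $(\mu,\nu)$ consists of multicurves. Put $\lambda=\Dil(\mu,\nu)$, and suppose that $a$ is another current realizing $\lambda$. Compare $a$ with $m$ at the pairs $(\mu,\nu+s\xi)$ and $(\mu+s\xi,\nu)$, for small $s>0$. This gives both inequalities between $i(\xi,a)/i(\mu,a)$ and $i(\xi,m)/i(\mu,m)$, for every current $\xi$. So $a$ is proportional to $m$, and it suffices to find a closed geodesic realizing $\lambda$.

The linear function $\Phi=\lambda\,i(\mu,\cdot)-i(\nu,\cdot)$ is non-negative on currents and vanishes at $m$. So it vanishes at every current that is bounded, as a measure, by a multiple of $m$. We are done if $m$ is supported on $\mu\cup\nu$.

Otherwise view $m$ as an invariant measure for the geodesic flow. Choose a transversal $\Sigma$ of positive measure that lies over a disc disjoint from $\mu\cup\nu$. If $\Sigma$ is small, every orbit segment with both ends in $\Sigma$ closes up to a closed geodesic, possibly non-primitive, passing through that disc. The value of $\lambda\rho_\mu-\rho_\nu$ on the segment then equals the value of $\Phi$ on the closed geodesic, so it is non-negative. The integral of this value over the first-return segments is $\Phi(m_1)$, for a current $m_1$ bounded by a multiple of $m$. The integral is therefore zero, and some first-return segment gives a closed geodesic with $\Phi=0$.
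\end{proof}

\section{Isometries are linear}

We call a pair $(F,G)$ as in Theorem~\ref{thm:pairs} a \emph{dual pair}.

\begin{proposition}\label{prop:linear}
Let $f$ be a $\ds$-isometry from an open ball in $\PCf(S)$ onto an open ball in $\PCf(S')$. Then there is a dual pair $(F,G)$ such that $F$ induces $f$.
\end{proposition}

\begin{proof}
Let $W$ and $W'$ be the convex open cones over the two balls. Fix a closed geodesic $b$ on $S$.

\smallskip\noindent\textbf{Step 1.} \emph{For each closed geodesic $c\neq b$ there are non-zero currents $c',b'$ on $S'$ such that}
\begin{equation}\label{eq:ratio}
\frac{i(\xi,c)}{i(\xi,b)}=\frac{i(f\xi,c')}{i(f\xi,b')}\qquad(\xi\in W).
\end{equation}
Write $q(\xi)$ for the logarithm of the left side. Let $V_0,V_1\subset W$ be non-empty open sets. Choose non-atomic currents $\eta_0\in V_0$ and $\eta_1\in V_1$, and a compact neighborhood $\K\subset W$ of the segment $[\eta_0,\eta_1]$. Let $L_b,L_c$ be given by Proposition~\ref{prop:lock}. For $t>0$ small and $\eta\in[\eta_0,\eta_1]$, the currents
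\[
\zeta^-=\eta+2tL_b,\qquad\zeta=\eta+t(L_b+L_c),\qquad\zeta^+=\eta+2tL_c
\]
lie in $\K$. By locking, for all $\xi$ near $\zeta$,
\[
\ds(\zeta^-,\xi)=q(\xi)-q(\zeta^-),\quad
\ds(\xi,\zeta^+)=q(\zeta^+)-q(\xi),\quad
\ds(\zeta^-,\zeta^+)=q(\zeta^+)-q(\zeta^-).
\]
Let $c'$ and $b'$ realize $\Dil(f\zeta^-,f\zeta^+)$ and $\Dil(f\zeta^+,f\zeta^-)$, and put $q'=\log\big(i(f\,\cdot,c')/i(f\,\cdot,b')\big)$. The function $q'$ is $1$-Lipschitz for $\ds$, so
\[
q'(\xi)-q'(\zeta^-)\le q(\xi)-q(\zeta^-),\qquad q'(\zeta^+)-q'(\xi)\le q(\zeta^+)-q(\xi).
\]
The sum of these inequalities is an equality, by the choice of $c'$ and $b'$. So both are equalities, and after rescaling $c'$ the identity \eqref{eq:ratio} holds near $\zeta$.

Suppose that \eqref{eq:ratio} holds on an open set. Its two sides are non-constant there, so Lemma~\ref{lem:poly} and unique factorization show that $(c',b')$ is unique up to a common scalar. Thus the class of $(c',b')$ is locally constant on the set of points near which some identity \eqref{eq:ratio} holds. We have shown that this set contains a segment from $V_0$ to $V_1$, for any $V_0$ and $V_1$. Hence one pair $(c',b')$ works on a dense subset of $W$, and by continuity on all of $W$.

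\smallskip\noindent\textbf{Step 2.} \emph{The current $b'$ can be chosen independently of $c$.}
By density and compactness in \ref{C1}, an identity \eqref{eq:ratio} holds with $c$ replaced by any current $a$ not proportional to $b$. Write it as $a/b=a'/b'_a$, regarding currents as linear forms. For two such currents,
\[
\frac{a_1'}{b'_{a_1}}+\frac{a_2'}{b'_{a_2}}=\frac{(a_1+a_2)'}{b'_{a_1+a_2}}
\]
as rational functions, by Lemma~\ref{lem:poly}. If $b'_{a_1}$ and $b'_{a_2}$ were not proportional, the left side would have poles along two hyperplanes, and the right side along only one. So we may take $b'_a=b'$ for all $a$.

Put $Ga=a'$ and $G(tb)=tb'$. For $\xi\in W$, let $F\xi$ be the representative of $f\xi$ with $i(F\xi,b')=i(\xi,b)$. Then
\begin{equation}\label{eq:dual}
i(F\xi,Ga)=i(\xi,a)\qquad(\xi\in W,\ a\in\C(S)).
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{The maps $F$ and $G$ extend to a dual pair.}
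Let $F_1,G_1$ be the maps obtained in the same way from $f^{-1}$. Writing $F_1F\xi=\lambda(\xi)\xi$, we get $\lambda(\xi)\,i(\xi,G_1Ga)=i(\xi,a)$ for all $a$. Divide two of these identities and use unique factorization. This shows that $\lambda$ is constant, so $G_1G$ is a homothety. The same holds for $GG_1$, so $G$ is a bijection.

Let $\mu$ be any current. For $\xi\in W$ and small $t>0$, the signed measure $m=\big(F(\xi+t\mu)-F\xi\big)/t$ satisfies $i(m,Ga)=i(\mu,a)$ for all $a$. By \ref{C2}, it does not depend on $\xi$ or $t$. We have $m\ge-F\xi/t$, and $F\xi$ can be taken to be a multiple of either of two distinct closed geodesics. So $m\ge0$. Setting $F\mu=m$ extends $F$ and \eqref{eq:dual} to all of $\C(S)$. Extend $F_1$ likewise. Then $F_1F$ and $FF_1$ are homotheties by \ref{C2}, so $F$ is a bijection.
\end{proof}

\section{Automorphisms of the intersection form}

The class of dual pairs is closed under composition, inversion and exchanging the two maps. If $(F,G)$ is a dual pair, then $F$ and $G$ are linear homeomorphisms by \ref{C2}. They preserve filling currents and $\Dil$. If $(\mu,\nu)$ is locked at $c$, then $(F\mu,F\nu)$ is locked at $Gc$. By Proposition~\ref{prop:lock} and Lemma~\ref{lem:converse}, both $F$ and $G$ therefore induce bijections $\bar F,\bar G$ between the sets of closed geodesics.

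\subsection{Simple closed geodesics}

\begin{lemma}\label{lem:simple}
There are $\lambda>0$ and a homeomorphism $\varphi\colon S\to S'$ such that $F=\lambda\varphi_*$ and $G=\lambda^{-1}\varphi_*$ on simple closed geodesics.
\end{lemma}

\begin{proof}
For a set $P$ of closed geodesics, let $P^\perp$ be the set of closed geodesics having zero intersection with every member of $P$. Then $\bar F(P^{\perp\perp})=\bar F(P)^{\perp\perp}$, and likewise for $\bar G$.

A finite set $P$ satisfies $P^{\perp\perp}=P$ exactly when its members are simple and disjoint. If they are, any other closed geodesic crosses either a member of $P$ or a closed geodesic in the complement of $P$. If they are not, a component of the union of $P$ carries infinitely many closed curves, and all of them lie in $P^{\perp\perp}$.

So $\bar F$ and $\bar G$ induce isomorphisms of curve complexes. These complexes have dimension $3\operatorname{genus}-4$, so the genera agree. Every automorphism of the curve complex is induced by a homeomorphism \cite{Iva}, so we may assume that $S'=S$ and that $\bar F$ fixes all simple closed geodesics. A simple closed geodesic $b$ and its image $\bar Gb$ are then disjoint from the same simple closed geodesics, so they are equal.

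Write $Fa=w_aa$ and $Gb=v_bb$ for simple $a,b$. Then $w_av_b=1$ whenever $a$ crosses $b$. Any two simple closed geodesics are crossed by a third, so $w$ is constant and $v=1/w$.
\end{proof}

For the rest of this section, until the proofs of the theorems, $(F,G)$ is a dual pair on $S$ in which both maps fix every simple closed geodesic. Fix a non-separating simple closed geodesic $\alpha$, and label its sides $+$ and $-$. We call its lifts \emph{lines}, and the components of their complement \emph{regions}. The lines are the edges of a tree whose vertices are the regions.

\subsection{Windows}
A \emph{window of order $p\geq0$} is a sequence $W=(A_0,\dots,A_{p+1})$ of lines forming an embedded path in this tree. Write $\nu(W)$ for the $\nu$-measure of the geodesics crossing all these lines. An \emph{arc} is a $\Gamma$-orbit of windows of order $0$, taken up to reversal. It has type $++$, $+-$ or $--$, according to the sides of $\alpha$ at which it ends. A closed geodesic crossing $\alpha$ exactly $p$ times has $p$ arcs, counted with multiplicity. No window is reversed by an element of $\Gamma$, since the square of that element would fix two lines.

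The next lemma is a finite form of Otal's argument \cite{Ota}.

\begin{lemma}\label{lem:window}
Let $\nu,\nu'$ be multicurves and let $p\ge0$. Suppose that $i(\nu,c)=i(\nu',c)$ for every closed geodesic $c$ such that $i(c,\alpha)=p$ and, if $p\ge1$, some arc of $c$ has multiplicity one. Then $\nu(W)=\nu'(W)$ for every window $W$ of order $p$.
\end{lemma}

\begin{proof}
Let $Y$ be the region between $A_0$ and $A_1$, with stabilizer $H$. Let $\gamma Y$ be the region between $A_p$ and $A_{p+1}$. Let $x_1,x_2$ and $y_1,y_2$ be the endpoints of $A_0$ and of $A_{p+1}$, in the cyclic order $x_1,x_2,y_1,y_2$. Choose distinct limit points $\xi^\pm$ of $H$ that are not fixed points of elements of $\Gamma$. Choose a point $z$ on the geodesic $\xi^-\xi^+$ that is on no lift of $\nu$, $\nu'$ or $\alpha$.

Since $H$ is non-elementary, for $j,l\in\{1,2\}$ there are sequences $r_j\in H$ and $s_l\in\gamma H$ such that
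\[
r_jz\to\xi^+,\qquad P_j:=r_j^{-1}z\to x_j,\qquad Q_l:=s_lz\to y_l,\qquad s_l^{-1}z\to\xi^- .
\]
We suppress the index of the sequences. The elements $g_{jl}=r_js_l$ satisfy $g_{jl}^{\pm1}z\to\xi^\pm$, so their axes pass arbitrarily close to $z$. Eventually
\[
i(\sigma,g_{jl})=\rho_\sigma(z,g_{jl}z)=\rho_\sigma(P_j,Q_l)\qquad\text{for }\sigma\in\{\nu,\nu',\alpha\}.
\]
In particular $i(\alpha,g_{jl})=p$. If $p\geq1$, then $p-1$ of the arcs of $g_{jl}$ are constant along the sequence. The remaining arc joins the lines $s_l^{-1}A_p\to\xi^-$ and $r_jA_1\to\xi^+$, so it eventually has multiplicity one. Thus the hypothesis applies to $g_{jl}$.

A lift $\lambda$ of a component of $\nu$ contributes $-2\big(\chi_\lambda(P_1)-\chi_\lambda(P_2)\big)\big(\chi_\lambda(Q_1)-\chi_\lambda(Q_2)\big)$ to
\[
\rho_\nu(P_1,Q_1)+\rho_\nu(P_2,Q_2)-\rho_\nu(P_1,Q_2)-\rho_\nu(P_2,Q_1).
\]
The lifts with non-zero contribution meet a fixed compact set. Eventually they are exactly the lifts crossing both $A_0$ and $A_{p+1}$, and each contributes $2$. So the sum is eventually $2\nu(W)$. The same holds for $\nu'$.
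\end{proof}

Let $\Once$ be the set of closed geodesics crossing $\alpha$ exactly once.

\begin{lemma}\label{lem:induction}
If $F$ and $G$ fix every element of $\Once$, then $F=G=\mathrm{id}$.
\end{lemma}

\begin{proof}
We show by induction on $p\ge1$ that $(F\nu)(W)=\nu(W)=(G\nu)(W)$ for all multicurves $\nu$ and all windows $W$ of order $p$. For $p=1$ this follows from Lemma~\ref{lem:window}, since $i(F\nu,c)=i(F\nu,Gc)=i(\nu,c)$ for $c\in\Once$, and likewise for $G$.

Assume the claim for $p$. Let $c$ cross $\alpha$ exactly $p+1$ times and have an arc of multiplicity one. By Lemma~\ref{lem:window}, it suffices to show that $F$ and $G$ fix $c$. Let $(A_k)_{k\in\Z}$ be the lines crossed by a lift $\tilde c$. Up to the period of $\tilde c$, there are $p+1$ windows of order $p-1$ along it. Together with their reverses, they are pairwise inequivalent under $\Gamma$. Indeed, all but one contain the special arc, and these are told apart by its position and direction. They also have trivial stabilizers. Hence, among the windows of order $p$ crossed by lifts of $c$, each of them has exactly one extension in each direction, namely the one along $\tilde c$.

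By the inductive hypothesis, lifts of $\bar Fc$ and of $c$ cross the same windows of order $p$. So some lift of $\bar Fc$ crosses $A_0,\dots,A_{p+1}$, and then it crosses every $A_k$. It equals $\tilde c$. Since $i(Fc,\alpha)=i(c,\alpha)$, we get $Fc=c$. The same argument applies to $G$.

Now let $c$ be any closed geodesic crossing $\alpha$, with lines $A_k$ as above. For every $n$, some lift of $\bar Fc$ crosses $A_{-n},\dots,A_n$. Only finitely many lifts cross both $A_0$ and $A_1$, so $Fc=c$. Multiples of such geodesics are dense. Hence $F=\mathrm{id}$, and $G=\mathrm{id}$ by symmetry.
\end{proof}

\subsection{Curves crossing once}
Fix a line $A$. On each side of $A$, give every other line bounding the adjacent region a real coordinate: the position on $A$ of the common perpendicular, divided by $\ell(\alpha)$. A \emph{strand} of a closed geodesic is a lift crossing $A$, taken modulo the stabilizer of $A$. It has coordinates $(u,v)\in\R^2/\Z(1,1)$, given by the lines it crosses next on the $-$ side and on the $+$ side. The Dehn twist $T$ about $\alpha$, suitably oriented, preserves arcs and sends $(u,v)$ to $(u,v+1)$. Each $+-$ arc belongs to exactly one $T$-orbit in $\Once$.

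Suppose that $b$ and $c$ cross $\alpha$ and have no arc in common. For a strand $s=(u,v)$ of $b$ and a strand $s'=(u',v')$ of $c$, put $\theta(s,s')=\lfloor v-v'\rfloor-\lfloor u-u'\rfloor$. Then
\begin{equation}\label{eq:kink}
i(b,c)=i_0(b,c)+\sum_{s,s'}|\theta(s,s')|,
\end{equation}
where $i_0$ depends only on the arcs of $b$ and $c$. Indeed, a lift of $b$ and a lift of $c$ cross at most one common line. If they cross none, whether they meet is decided by their arcs. The strand $s$ meets the $n$th translate of $s'$ exactly when $n$ lies between $u-u'$ and $v-v'$. We identify an element of $\Once$ with its unique strand.

\begin{lemma}\label{lem:once}
The maps $F$ and $G$ permute $\Once$ and commute with $T$ on it. For $b,c\in\Once$, we have $\theta(Fb,Gc)=\theta(b,c)$ whenever both sides are defined.
\end{lemma}

\begin{proof}
Consider the multicurves all of whose components cross $\alpha$. This class is preserved by $F$. Two such multicurves have the same weighted arcs if and only if they have the same intersection with every closed geodesic in $\{\alpha\}^\perp$. One implication is clear, and the other is Lemma~\ref{lem:window} with $p=0$. Since $\bar G$ preserves $\{\alpha\}^\perp$, the map $F$ induces a linear automorphism of the cone of weighted arc systems of these multicurves.

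This cone consists of the finite positive combinations of arcs in which the types $++$ and $--$ have equal total weight. Its extreme rays are spanned by the $+-$ arcs, and by the sums $e+f$ of a $++$ arc and a $--$ arc. A ray of the second kind occurs in a relation
\[
(e+f)+(e'+f')=(e+f')+(e'+f)
\]
among distinct extreme rays. A ray of the first kind occurs in no linear relation among distinct extreme rays. So $F$ permutes the rays of the first kind.

Let $c\in\Once$ and write $Fc=wc'$. All arcs of $c'$ are equal to one $+-$ arc, which depends only on the arc of $c$. Choose a simple $\beta\in\Once$ whose arc differs from both of these. We have $i(c,T^k\beta)=i(Fc,T^k\beta)$ for all $k$. By \eqref{eq:kink}, the function
\[
k\longmapsto|\theta(c,\beta)-k|-w\sum_s|\theta(s,\beta)-k|
\]
is constant, where $s$ runs over the strands of $c'$. Taking second differences gives $\theta(s,\beta)=\theta(c,\beta)$ for every $s$. So all strands of $c'$ have the same coordinates. The coordinates determine the successive lines crossed by a lift, so $c'\in\Once$ and $w=1$. The identity $\theta(Fc,\beta)=\theta(c,\beta)$, applied also to $Tc$, gives $FTc=TFc$.

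The same holds for $G$ and for the inverse maps. The last claim follows from \eqref{eq:kink} and the identity $i(T^kFb,Gc)=i(T^kb,c)$.
\end{proof}

\begin{lemma}\label{lem:order}
Either $F=G=\mathrm{id}$, or $S$ has genus two and $F$ and $G$ are both induced by the hyperelliptic involution.
\end{lemma}

\begin{proof}
Fix a simple $\beta\in\Once$, and translate the coordinates so that $\beta=(0,0)$. Let $\Omega$ be the set of $c\in\Once$ for which $\theta(c,\beta)$ is defined and equal to zero. It contains one element of each $T$-orbit other than that of $\beta$, and it is preserved by $F$ and $G$. We regard $\Omega$ as a subset of $(0,1)^2$. Distinct elements differ in both coordinates.

We first check a density property.
\begin{itemize}
\item[(D)] Let $I$ be an open interval whose endpoints are among $0$, $1$ and the $u$-coordinates of $\Omega$. Let $J$ be such an interval for $v$. Then $\Omega\cap(I\times J)$ is infinite.
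\end{itemize}
Let $H$ be the stabilizer of the region on the $+$ side of $A$. Choose $\gamma$ so that this region lies on the $-$ side of $\gamma A$. For $h\in H$, the element $h\gamma$ belongs to $\Once$, and its coordinates are those of the lines $\gamma^{-1}h^{-1}A$ and $h\gamma A$. Between any two lines bounding a region there are uncountably many limit points of its stabilizer. We can make $h$ and $h^{-1}$ converge to any two limit points of $H$, and (D) follows.

Write $b\prec c$ if $u_b<u_c$ and $v_b>v_c$, and write $b<c$ if $u_b<u_c$ and $v_b<v_c$. Two distinct elements of $\Omega$ are comparable in exactly one of these orders. Also, $b\prec c$ if and only if $\theta(b,c)=1$. Put $Q(b)=\{c:b\prec c\}$. By Lemma~\ref{lem:once}, the sets $G(Q(b))$ and $Q(Fb)$ differ by finitely many elements. By (D), the set $Q(b')\setminus Q(b)$ is finite exactly when $b=b'$ or $b\prec b'$. Hence $F$ is an automorphism of $\prec$.

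So $F$ either preserves or reverses each relation $b<c$. Suppose that $b<c$ and $b<c'$. If $c$ and $c'$ are $\prec$-comparable, then $F$ treats the two relations alike, since otherwise $Fc$ and $Fc'$ would be $<$-comparable. In general, (D) gives $c''>b$ with $c''\prec c$ and $c''\prec c'$, so again $F$ treats them alike. Thus the behavior of $F$ on $b<c$ depends only on $b$. By symmetry it depends only on $c$. Any two elements have a common $<$-upper bound, so $F$ preserves $<$ everywhere or reverses it everywhere.

Suppose that $F$ preserves $<$. Then it preserves the linear order given by $u$. It also preserves intersection with a filling sum of simple closed geodesics, so its orbits in $\Omega$ are finite. Therefore $F$ is the identity on $\Omega$. For each $c\in\Omega$, the sets $\{b:b\prec c\}$ and $\{b:b\prec Gc\}$ now differ by finitely many elements, so $Gc=c$ by (D). Both maps fix $\Once$ pointwise, and Lemma~\ref{lem:induction} gives $F=G=\mathrm{id}$.

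In genus at least three, choose three disjoint simple closed geodesics with connected complement. Choose $\alpha$ crossing each of them once, and let $\beta$ be one of them. By \eqref{eq:kink}, the other two lie in $\Omega$ and are $<$-comparable. They are fixed by $F$, so $F$ preserves $<$.

In genus two, the hyperelliptic involution $\iota$ fixes all simple closed geodesics. It exchanges two pairs of pants, so it moves a figure-eight curve. By the previous argument, $\iota_*$ must reverse $<$. Hence $F$ or $\iota_*F$ preserves $<$.
\end{proof}

\subsection{Proofs of the rigidity theorems}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Combine Lemmas~\ref{lem:simple} and~\ref{lem:order}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ivanov}]
Take $F=G$ in Theorem~\ref{thm:pairs}, so that $\lambda=1$. The action of $\Mod(S)$ on closed geodesics is faithful, since only the identity and the hyperelliptic involution in genus two fix all simple ones \cite{FM}.

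Now let $F$ be a bijection of the set of closed geodesics that preserves $i$, and extend it linearly to multicurves. If multicurves $\mu_n$ converge, then $i(F\mu_n,c)$ converges for every closed geodesic $c$. So $F\mu_n$ converges, by \ref{C1} and \ref{C2}. Thus $F$ and $F^{-1}$ extend to mutually inverse maps of $\C(S)$ preserving $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:royden}]
A map preserving $d$ preserves $\ds$. So $f$ maps each small $\ds$-ball in $U$ onto a ball. By Proposition~\ref{prop:linear} and Theorem~\ref{thm:pairs}, it agrees there with some $\varphi_*$. If two such maps agree projectively on an open set, then by linearity they are proportional, and so they are equal. Hence the isotopy class of $\varphi$ is unique and locally constant. It is constant because $U$ is connected.
\end{proof}

\section{Quasi-isometric rigidity}

\subsection{Counting crossings}
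In this subsection and the next, $\mu$ is a non-atomic current of full support. Then $\rho=\rho_\mu$ is a proper metric on $\HH$, and distances are measured with $\rho$. Put $|a|=i(\mu,a)$ and
\[
r(x)=\min_{\gamma\ne1}\rho(x,\gamma x),\qquad
\sys(\mu)=\min_xr(x),\qquad
\Mar(\mu)=\min_x\min_{gh\ne hg}\max\{\rho(x,gx),\rho(x,hx)\}.
\]
Call a segment \emph{radial} for a subgroup $H\le\Gamma$ if some $H$-invariant $1$-Lipschitz function embeds it isometrically in $\R$.

\begin{lemma}\label{lem:radial}
If $p$ and $p'$ lie on distinct $H$-translates of a segment that is radial for $H$, then $\rho(p,p')\ge r(p)/2$.
\end{lemma}

\begin{proof}
Write $p'=\gamma q$, where $\gamma\in H\setminus\{1\}$ and $q$ is on the same translate as $p$. The Lipschitz function shows that $\rho(p,q)\le\rho(p,p')$. So $\rho(p,\gamma p)\le\rho(p,p')+\rho(q,p)\le2\rho(p,p')$.
\end{proof}

\begin{lemma}\label{lem:self}
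Let $g,h\in\Gamma$ have disjoint axes. After replacing $h$ by $h^{-1}$ if necessary, $i(g^kh,g^kh)\ge2k$ for all $k\ge1$.
\end{lemma}

\begin{proof}
Arrange that the fixed points occur in the cyclic order $g^-,h^-,h^+,g^+$, and put $c=g^kh$. Then $c$ maps $[h^+,g^+]$ into $(g^kh^+,g^+)$, and $c^{-1}$ maps $[g^-,h^-]$ into $(g^-,h^-)$. So the fixed points of $c$ lie in these two open intervals, and the axis of $c$ crosses its translate by $g^j$ whenever $0<|j|\le k$. The double cosets $\langle c\rangle g^j\langle c\rangle$ are distinct, as one sees by abelianizing the free group $\langle g,h\rangle$.
\end{proof}

\subsection{Separated sets in the thin part}

\begin{proposition}\label{prop:thin}
Let $\mu_n$ be non-atomic currents of full support with $\ds(\mu_n,O)\to\infty$. After passing to a subsequence, there is a constant $C$ with the following property. For all $N$ and $\varepsilon>0$, and all large $n$, there are non-zero currents $\sigma_1,\dots,\sigma_N$ and a closed geodesic $a_0$ such that
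\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sigma_j\preceq C\mu_n$;
\item $i(\sigma_j,\sigma_j)\ge i(\mu_n,\sigma_j)/C$;
\item $i(\sigma_l,\sigma_j)\le\varepsilon\,i(\mu_n,\sigma_j)$ whenever $l<j$;
\item $i(\sigma_j,a_0)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $\mu$ for $\mu_n$. After passing to a subsequence, one of the following two cases holds.

\smallskip\noindent\textbf{Case I.} \emph{The ratio $\Mar(\mu)/\sys(\mu)$ tends to infinity.}

Choose $w$ with $\sys(\mu)<w<\Mar(\mu)/4$ that is not the length $|g|$ of any element. The \emph{$w$-tube} of a primitive element $g$ is the set $\{x:\rho(x,gx)\le w\}$. By \eqref{eq:disp}, a non-empty tube contains the axis of $g$ and is star-shaped about every point of that axis. Also by \eqref{eq:disp}, we have $r>w$ outside the tubes.

Let $D$ be the least distance between the tubes of two non-commuting elements. Since $\Mar(\mu)\le w+2D$, we have $D>w$. Let $\omega=[x,y]$ realize $D$, with $x$ in the tube of $g$ and $y$ in the tube of $h$. The distance to the union of all tubes shows that the two halves of $\omega$ are radial for $\Gamma$, and that $r\ge w$ on $\omega$. In particular, $x$ and $y$ are off the axes of $g$ and $h$. The convex polygonal lines
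\[
P_g=\bigcup_jg^j[x,gx],\qquad P_h=\bigcup_jh^j[y,hy]
\]
lie in the tubes of $g$ and $h$. So distinct translates of either one are at distance at least $D$.

Put $k=\lceil D/w\rceil$ and $c=g^kh$, with $h$ oriented as in Lemma~\ref{lem:self}. Put $\sigma_w=wc$. The curve $c$ is represented by $k$ copies of $[x,gx]$, two copies of $\omega$ and one copy of $[y,hy]$. Thus $|c|\le(k+1)w+2D\le5D$, while $i(c,c)\ge2k$. This gives (b).

Let $a$ be a closed geodesic. In one period, a lift of $a$ crosses at most $|a|/D$ translates of $P_g$, each at most twice. The same holds for $P_h$. By Lemma~\ref{lem:radial}, it meets at most $2|a|/w$ translates of each half of $\omega$ in one period. Therefore
\[
w\,i(c,a)\le w(k+1)\frac{2|a|}{D}+2w\,\frac{4|a|}{w}\le14|a|.
\]
This gives (a). Taking $a=c$ also gives $|c|\ge kw/7$.

A closed geodesic with $|a|<w$ misses $\omega$, since $r<w$ along it. Its lifts are axes of tubes, so they also miss $P_g$ and $P_h$. Taking $a_0$ with $|a_0|=\sys(\mu)$ gives (d).

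Now let $w'<w$, and let $c'$ and $\omega'$ be constructed in the same way from $w'$. Extend $\omega'$ at each end by a segment reaching the corresponding axis. Represent $c'$ by two copies of this extended path, together with loops along the two closed geodesics. We count meetings with the representative of $c$ above.
\begin{itemize}
\item The two closed geodesics miss it, by the previous paragraph.
\item Each added segment lies in a $w'$-tube. So it misses the translates of $\omega$, and it meets at most one translate of $P_g$ and one of $P_h$.
\item Each half of $\omega'$ is radial. Two of its points that lie on translates of $P_g$ are therefore within distance $w<D$ of each other. So it meets at most one translate of $P_g$, and likewise at most one of $P_h$. By Lemma~\ref{lem:radial}, at most $1+2D/w$ of its translates meet $\omega$.
\end{itemize}
A segment meets a translate of $P_g$ or $P_h$ in at most four edges. Hence
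\[
i(c,c')\le32(k+1)+8(1+2k)\le88k,
\qquad\text{so}\qquad
i(\sigma_{w'},\sigma_w)\le616\,\frac{w'}{w}\,i(\mu,\sigma_w).
\]
For large $n$ there are $N$ admissible values $w_1<\dots<w_N$ with successive ratios at least $616/\varepsilon$. The currents $\sigma_{w_j}$ then satisfy (c).

\smallskip\noindent\textbf{Case II.} \emph{The ratio $\Mar(\mu)/\sys(\mu)$ is bounded.}

Rescale so that $\sys(\mu)=1$. Below, constants do not depend on $n$ or $k$. Two segments of length at most $1/4$ cross at most once in $S$. Cutting closed geodesics into such segments gives
\begin{equation}\label{eq:sys}
i(a,c)\le25\,|a|\,|c|.
\end{equation}

Consider a finite system $M$ of closed geodesics whose union is connected and is not a simple curve. Call $M$ \emph{admissible} if $|M|$ is bounded after passing to a subsequence and moving each $\mu_n$ by a mapping class. These operations do not affect the statement. By \eqref{eq:sys}, systems of bounded length have boundedly many crossings, so they lie in finitely many $\Mod(S)$-orbits.

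Admissible systems exist. Take $g,h$ realizing $\Mar(\mu)$. Use these two curves if their axes cross, and otherwise use the non-simple curve $gh^{\pm1}$ from Lemma~\ref{lem:self}. Choose an admissible $M$ for which the subsurface $Z$ filled by $M$ contains as many disjoint non-peripheral simple curves as possible.

If $Z=S$, then $\mu\preceq CM$ by compactness, and $M\preceq C\mu$ by \eqref{eq:sys}. This contradicts $\ds(\mu_n,O)\to\infty$. So $Z$ has a geodesic boundary component $\alpha$. Its length $|\alpha|$ is bounded, since $\alpha$ is homotopic into the graph $M$. We claim that
\begin{equation}\label{eq:wide}
\Dil(\mu_n,\alpha)\to0.
\end{equation}
If not, then along a subsequence there are closed geodesics $a$ with $|a|\le C\,i(a,\alpha)$. A lift of $a$ crosses three consecutive lifts $A_1,A_2,A_3$ of $\alpha$ within length $2C$. The product of the primitive translations along $A_1$ and $A_3$ has bounded length. Its axis crosses $A_2$, as one sees in the tree dual to $\alpha$. Adding this curve to $M$ gives an admissible system in whose subsurface $\alpha$ is non-peripheral. This contradicts the choice of $M$.

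Let $U$ be the open annulus of $Z\setminus M$ adjacent to $\alpha$. Let $\widetilde U$ be a lift, bounded by a lift $A$ of $\alpha$, and let $g$ generate its stabilizer. The region $\widetilde U$ is convex. Fix a point $x$ of its boundary that lies on a lift of $M$. Let $h\in\pi_1(Z)$ be a conjugate of $g^{\pm1}$ that does not commute with $g$, oriented as in Lemma~\ref{lem:self}. Put $c_k=g^kh$.

The point $x$ is joined to $gx$ and to $hx$ by paths over the graph $M$. So for every current $\xi$,
\begin{equation}\label{eq:graph}
\rho_\xi(x,gx)+\rho_\xi(x,hx)\le C\,i(\xi,M),\qquad\text{and hence}\qquad c_k\preceq CkM.
\end{equation}
Since $i(M,\alpha)=0$, the numbers $i(M,c_m)$ are bounded independently of $m$. Therefore $|c_k|\le Ck$ and $i(c_k,c_m)\le Ck$ for all $k$ and $m$.

Let $y\in A$ be a point nearest to $x$. The segment $[x,y]$ is radial for $\langle g\rangle$, and its interior lies in $\widetilde U$. Let $a$ be a closed geodesic that is neither $\alpha$ nor a member of $M$. The set $a\cap U$ has at most $i(a,M)+i(a,\alpha)$ components. By Lemma~\ref{lem:radial}, a component of length $t$ meets the projection of the open segment $(x,y)$ at most $1+2t$ times. Counting the endpoints as well, we get
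\[
\rho_a(x,y)\le2\,i(a,M)+2\,i(a,\alpha)+2|a|.
\]
Together with \eqref{eq:sys} and \eqref{eq:graph}, this yields
\[
i(c_k,a)\le k\,i(\alpha,a)+2\rho_a(x,y)+\rho_a(x,hx)\le\big((k+4)\Dil(\mu,\alpha)+C\big)|a|.
\]
By \eqref{eq:wide} and density, for each fixed $k$ we have $c_k\preceq C\mu$ once $n$ is large. Lemma~\ref{lem:self} then gives $|c_k|\ge2k/C$. So (a)--(d) hold with $a_0=\alpha$ and $\sigma_j=c_{k_j}$, where the $k_j$ increase with sufficiently large ratios.
\end{proof}

\begin{corollary}\label{cor:packing}
Suppose that $\ds(x_n,O)\to\infty$ in $\PCf(S)$. For every $r>0$ there is $R$ such that the balls $B(x_n,R)$ contain $r$-separated sets of unbounded cardinality.
\end{corollary}

\begin{proof}
Moving $x_n$ by at most $1$, we may assume that it is represented by a non-atomic current $\mu_n$ of full support. Let $C$ be as in Proposition~\ref{prop:thin}. Choose $\varepsilon$ with $\log(1/(2C\varepsilon))\ge r$, and put $\nu_j=\mu_n+\sigma_j/\varepsilon$. By (a), $\ds(\mu_n,\nu_j)\le\log(1+C/\varepsilon)$. For $l<j$, conditions (b)--(d) give
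\[
\frac{i(\nu_j,\sigma_j)}{i(\nu_l,\sigma_j)}\ge\frac1{2C\varepsilon},\qquad\frac{i(\nu_l,a_0)}{i(\nu_j,a_0)}=1.
\]
So $\ds(\nu_l,\nu_j)\ge r$.
\end{proof}

\subsection{Proofs of the coarse results}

\begin{proof}[Proof of Theorem~\ref{thm:qi}]
We work with $\ds$. Write $O=\Mod(S)\cdot b$ and $O'=\Mod(S')\cdot b'$, and let $\bar f$ be a quasi-inverse of $f$. Choose $r$ so that $\bar f$ sends $r$-separated sets to $1$-separated sets. Balls of a given radius centered on $O$ are compact and pairwise isometric, so their $1$-separated subsets have bounded cardinality. Corollary~\ref{cor:packing}, applied in $\PCf(S')$, shows that $f(O)$ lies within bounded distance of $O'$. In the same way, $\bar f(O')$ lies within bounded distance of $O$.

So there is a map $\hat f\colon\Mod(S)\to\Mod(S')$ with $f(\psi b)$ uniformly close to $\hat f(\psi)b'$, and there is a similar map for $\bar f$. Both group actions are metrically proper. Hence the two maps are coarsely Lipschitz for the word metrics and are coarse inverses of each other. Thus $\hat f$ is a quasi-isometry.

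The largest dimension of a quasi-flat in $\Mod(S)$ is $3\operatorname{genus}(S)-3$ \cite{BM}, so the genera agree. Every self quasi-isometry of $\Mod(S)$ is at bounded distance from a left multiplication \cite[Theorem~1.1]{BKMM}. This provides $\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sapir}]
Pinching a curve gives points arbitrarily far from $O$. By Corollary~\ref{cor:packing}, it is enough to show that every $R$-ball in $(\Teich(S),\ds)$ is covered by a number of unit balls that depends only on $R$ and $S$.

Take a Bers pants decomposition of the center of the ball. Let $(\ell_j,t_j)$ be Fenchel--Nielsen coordinates, with twists measured as lengths, and with $|t_j|\le\ell_j$ at the center. Let $w_j$ be the value of $1+|\log\ell_j|$ at the center. Throughout the ball, $\log\ell_j$ varies by at most $R$. The shortest curve dual to the $j$th pants curve has length $O(w_j)$ at the center, so $|t_j|\le C_Rw_j$ on the ball.

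Suppose that two points of the ball differ by at most $\delta$ in each $\log\ell_j$ and by at most $\delta w_j$ in each $t_j$. Pairs of pants whose bounded boundary lengths agree up to a factor $e^\delta$ are $(1+C_R\delta)$-quasiconformal by maps that are affine on the boundary \cite{Bis}. A $K$-quasiconformal map changes lengths of closed geodesics by a factor at most $K$ \cite{Wol}. The remaining twists have size at most $C_R\delta w_j$, so by the collar lemma they change lengths by a factor $1+O_R(\delta)$. The two points are therefore within distance $1$ when $\delta=\delta(R)$ is small. The number of such coordinate boxes needed to cover the ball depends only on $R$ and $S$.
\end{proof}

\section{Quasi-isometries supported in the thin part}

In this section $R$ is a large integer. The constants implied by $O(\cdot)$ and $\asymp$ do not depend on $R$.

\subsection{Turns}
Fix a simple closed geodesic $\alpha$ and an embedded one-sided collar $U$, bounded by $\alpha$ and an equidistant curve. Let $Z$ be the component of $S\setminus\alpha$ containing $U$. Let $M$ and $M_Z$ be closed geodesics filling $S$ and $Z$. Let $g\in\pi_1(Z)$ represent the core of $U$, and put $c_k=g^kh$ as in Case~II above.

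A \emph{turn} of a closed geodesic is a component of its intersection with $U$ that does not meet $\alpha$. Its \emph{width} is the length of its projection to $\alpha$, divided by $\ell(\alpha)$. Wider turns come closer to $\alpha$. For a multicurve $\xi$ whose turns have widths $k_j$ and weights $m_j$, put
\[
W_\xi(n)=i(\xi,\alpha)+2\sum_jm_j\min\{1,k_j/n\}.
\]
The function $W_\xi(n)$ is non-increasing, and $nW_\xi(n)$ is non-decreasing.

Call $\xi$ \emph{moderate} if $i(\xi,\alpha)\ge1$ and $i(\xi,M_Z)\le e^R\,i(M,M_Z)$. A geodesic meeting a fixed compact subset of the interior of $Z$ crosses $M_Z$ within bounded distance. So for moderate $\xi$, the total weight of the turns is $O(e^R)$, and segments of bounded length in such a compact set have $\rho_\xi$-length $O(e^R)$. By \eqref{eq:disp}, the $\rho_\xi$-length of a turn of width $n$ is $nW_\xi(n)+O(e^R)$, and so is $i(\xi,c_n)$.

We \emph{rewind} a turn by inserting a positive or negative power of $\alpha$ at its midpoint. This changes its nominal width by an integer. Suppose that we rewind some turns of a closed geodesic, and that all their old and new widths are large. The new curve can be drawn as a pseudo-orbit of the geodesic flow, with very small jumps inside those turns. By the shadowing lemma, its geodesic representative stays close to the old geodesic outside them. In particular, its wide turns have their nominal widths up to $O(1)$, and their endpoints move by $O(1)$.

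Put $k_0=e^{2R}$, and call a closed geodesic \emph{tame} if all its turns have width at most $3k_0$.

\begin{lemma}\label{lem:model}
For moderate filling multicurves $\mu$ and $\nu$,
\[
\Dil(\mu,\nu)\asymp\max\Big\{\sup_{a\text{ tame}}\frac{i(\nu,a)}{i(\mu,a)},\ \sup_{n\ge k_0}\frac{W_\nu(n)}{W_\mu(n)}\Big\}.
\]
\end{lemma}

\begin{proof}
The curves $c_n$ give the lower bound, because $nW_\xi(n)\ge k_0$ is much larger than $e^R$. For the upper bound, let $a$ be a closed geodesic, and let $n_1,\dots,n_s$ be the widths of its turns that exceed $2k_0$. Rewind these turns to width $k_0+O(1)$, obtaining a tame curve $a^\flat$. Cut $a$ and $a^\flat$ at the ends of these turns. For moderate $\xi$, and some $\Sigma\geq0$,
\[
i(\xi,a)=\Sigma+\sum_jn_jW_\xi(n_j)+O(se^R),\qquad i(\xi,a^\flat)=\Sigma+sk_0W_\xi(k_0)+O(se^R).
\]
Therefore $i(\xi,a)\asymp i(\xi,a^\flat)+\sum_jn_jW_\xi(n_j)$, and the upper bound follows.
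\end{proof}

\subsection{A coarse flow on a ball}
Choose $k_1$ and a smooth function $0\le\chi\le1$ supported in $[\log(5k_0),\log k_1]$, such that $|\chi'|\le R^{-2}$ and $\chi=1$ on an interval of length $R$. Let $\psi_t$ be the flow on $(0,\infty)$ generated by $\chi$ in the coordinate $\log k$. For $|t|\le R$, its derivative in this coordinate is $1+O(1/R)$.

Choose $T\ge k_1e^{2R}$. Put $\eta=M+T\alpha$, and let $\mathcal B_R$ be the open $\ds$-ball of radius $R$ about $\eta$. We scale multicurves $\mu\in\mathcal B_R$ so that $\eta\preceq\mu\preceq e^R\eta$. They are then moderate. Let $\mu_t$ be obtained from $\mu$ by rewinding every turn of width $k\in[5k_0,k_1]$ to width $\psi_t(k)+O(1)$.

\begin{lemma}\label{lem:flow}
For multicurves $\mu,\nu\in\mathcal B_R$ and $|s|,|t|\le R$, we have $\eta_t=\eta$ and
\[
\ds(\mu_t,\nu_t)=\ds(\mu,\nu)+O(1),\qquad
\ds(\mu_s,\mu_t)\le2|s-t|+O(1),\qquad
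\ds\big((\mu_{-t})_t,\mu\big)=O(1).
\]
\end{lemma}

\begin{proof}
The multicurve $\eta$ has no wide turns, so $\eta_t=\eta$. Let $a$ be tame. Insert the powers of $\alpha$ along the equidistant curves through the midpoints of the rewound turns. The geodesic $a$ crosses each of these curves exactly $i(a,\alpha)$ times. Applying this observation to the operation and to its inverse gives
\[
|i(\mu_t,a)-i(\mu,a)|=O(e^Rk_1)\,i(a,\alpha).
\]
In particular $\mu_t$ is moderate. Since $i(\mu,a)\ge T\,i(a,\alpha)$, we also get $i(\mu_t,a)\asymp i(\mu,a)$.

Next, we claim that
\begin{equation}\label{eq:W}
W_{\mu_t}(\psi_tn)\asymp W_\mu(n)\qquad(n\ge k_0).
\end{equation}
If $k\ge e^{-3R}n$, the bound on the derivative of $\psi_t$ gives $\min\{1,\psi_tk/\psi_tn\}\asymp\min\{1,k/n\}$. The remaining turns contribute $O(e^{-2R})$ to each side, and the bounded errors in the widths contribute $O(e^{-R})$. Both sides are at least $1$, so \eqref{eq:W} follows.

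These estimates remain valid after a second rewinding. With the last estimate in the proof of Lemma~\ref{lem:model}, they also show that $\mu_t$ is filling. The three claims now follow from Lemma~\ref{lem:model}, the monotonicity of $W_\mu(n)$ and $nW_\mu(n)$, and the bound $|\log\psi_s n-\log\psi_tn|\le|s-t|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
The function $\mu\mapsto\log\big(\Dil(\mu,\alpha)\,i(\mu,\alpha)\big)$ is $1$-Lipschitz on $\PCf(S)$. It is bounded below on $O$, and its value at $\eta$ is at most $\log(i(M,\alpha)/T)$. If $T$ grows quickly enough with $R$, the balls $\mathcal B_R$ are therefore disjoint from each other and from $O$.

Let $I$ be a set of large integers. For $R\in I$ and a multicurve $\mu\in\mathcal B_R$, put
\[
t(\mu)=\tfrac18\big(R-\ds(\mu,\eta)\big),\qquad f_I(\mu)=\mu_{t(\mu)}.
\]
On the other points of $\mathcal B_R$, define $f_I$ using a multicurve in $\mathcal B_R$ within distance $1$. Outside these balls, let $f_I$ be the identity.

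The function $t$, extended by zero, is $\frac18$-Lipschitz on $\PCf(S)$ for each ball. So Lemma~\ref{lem:flow} gives
\[
|\ds(f_I\mu,f_I\nu)-\ds(\mu,\nu)|\le\tfrac12\ds(\mu,\nu)+O(1)
\]
for all $\mu,\nu$, whether or not they lie in the same ball. If $\nu\in\mathcal B_R$ and $\mu=\nu_{-t(\nu)}$, then $t(\mu)=t(\nu)+O(1)$, so $f_I(\mu)$ is within bounded distance of $\nu$. Thus $f_I$ is a quasi-isometry, and it is the identity on $O$.

Finally, let $R\in I$. Choose an integer $k$ with $\chi=1$ on $[\log k,\log k+R/2]$, and put $\mu=\eta+e^{R/2}c_k$. Since $k\le T$ and $M$ is filling, we have $c_k\preceq k\alpha+O(1)M\preceq O(1)\eta$. So $\ds(\mu,\eta)\le R/2+O(1)$, and $t=t(\mu)$ lies between $R/16-O(1)$ and $R/8$. The curve $c_k$ has one turn of width $k+O(1)$, and its other turns have bounded width. By \eqref{eq:W},
\[
W_{\mu_t}(ke^t)\asymp W_\mu(k)\asymp e^{R/2},\qquad\text{while}\qquad W_\mu(ke^t)\asymp e^{R/2-t}.
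\]
Since $i(\mu_t,\alpha)=i(\mu,\alpha)$, Lemma~\ref{lem:model} gives $\ds(\mu,f_I\mu)\ge R/16-O(1)$. Hence $f_I$ and $f_J$ are at infinite distance whenever $I$ and $J$ have infinite symmetric difference.
\end{proof}

\section{Further questions}

We have proved Theorem~\ref{thm:flex} only for $\ds$, since the construction does not control entropy.

\begin{question}
Is every quasi-isometry of $(\PCf(S),d)$ at bounded distance from a mapping class? What is the full quasi-isometry group of $(\PCf(S),\ds)$?
\end{question}

Theorem~\ref{thm:royden} assumes that the image is open. Pulling currents back by a finite covering gives $\ds$-isometric embeddings whose image is not open.

\begin{question}
Does every isometric embedding of $(\PCf(S),\ds)$ into $(\PCf(S'),\ds)$ arise from a covering $S'\to S$?
\end{question}

\end{document}
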